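\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Pinch-off at a cusp]{Finite-time pinch-off and cusp formation in Stokes flow with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a three-dimensional viscous drop that moves under surface tension alone, in the quasi-stationary Stokes approximation. We prove that an analytic axisymmetric toroidal drop with a small, nondegenerate hole, for instance a round torus, closes this hole in finite time. The neck of gas in the hole shrinks linearly in time and the curvature blows up, while the velocity and the dissipation rate stay bounded. The limit interface has two point cusps joined at their tips. The singularity is stable under small axisymmetric analytic perturbations.
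\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A viscous drop $\Omega(t)\subset\R^3$ driven by the surface tension of its boundary $S(t)$ obeys
\begin{align}
\label{P1} -\divv \Pi(u,p)=0,\qquad \divv u=0 \quad&\text{ in }\Omega(t),\\
\label{P2} \Pi(u,p)\,\nu=-H\nu,\qquad V=u\cdot\nu\quad&\text{ on }S(t).
\end{align}
Here $\Pi(u,p)=2Du-pI$ is the stress and $Du=\sym\nabla u$. Further, $\nu$ is the outer unit normal, $H=\divv_S\nu$ is the sum of the principal curvatures, and $V$ is the normal velocity. Inertia is neglected and the surrounding gas is passive. Viscosity and surface tension are scaled to one. For a given shape, $u$ is determined up to a rigid motion, which does not affect the evolution of the shape. The purpose of this paper is to show that a smooth connected interface can develop cusps in finite time, at a moment when the drop changes its topology.

Our drops are solids of revolution. Let $(r,\vartheta,z)$ be cylindrical coordinates. We fix a closed curve $\Gamma$ in the $(r,z)$-plane that touches the axis $r=0$ at the origin and otherwise lies in $\{r>0\}$. For $m>0$ we move the interior of $\Gamma$ away from the axis by the distance $m$ and rotate it. This gives a solid torus $\Omega_m$ with boundary $S_m$. Its hole is a neck of gas with radius $m$ and length of order $\sqrt m$. The model case is the round torus
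\[
\Omega_m=\{(r-1-m)^2+z^2<1\}.
\]

{\bf Earlier work, motivation and what is new:}
Bothe, Druet and Haller \cite{BDH} investigate elliptic transmission problems across an interface with a point cusp, locally of the form $z=\sigma(r)$ with $\sigma'(0+)=+\infty$. In their work the cusp is given. Much of their motivation comes from drops and bubbles, where cusps are seen ahead of changes of topology. They recall the question, discussed in \cite{JM,Sh}, whether a true cusp can coexist with surface tension. For steady plane flow, the exact solution of Jeong and Moffatt \cite{JM} points to a negative answer: the apparent cusp has a finite, though exponentially large, curvature. We show that for the three-dimensional evolution problem the answer is affirmative, and that surface tension itself creates the cusp.

Problem \eqref{P1}, \eqref{P2} is locally well posed, its solutions are analytic for positive times, and drops close to a ball converge to a ball \cite{GP,FR,EP}. Much less has been proved about singularities. In the plane, complex variables yield exact solutions, some of which end in a self-contact \cite{Hop,TV}. A spherical void in a spherical drop collapses in finite time \cite{MS}; in this explicit example a whole component of the boundary disappears. For the free-surface Navier--Stokes equations, splash singularities were constructed in \cite{CCFGG,CS}. There two smooth parts of the surface collide, and the curvature stays bounded.

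Pinch-off, in which a neck shrinks to a point, is a singularity of a different kind. It has been studied extensively by formal asymptotics, computation and experiment \cite{EF}, and it has been proved for one-dimensional models of slender jets \cite{Ren}. The shrinking of toroidal drops was observed in \cite{PF}. For a neck of a nearly inviscid fluid in a very viscous liquid, Doshi et al.\ \cite{Dos} found that the radius decreases at constant speed and that the profile remains a parabola which remembers the initial data. The law that we prove is the one predicted in \cite{Dos}. We know of no earlier proof of pinch-off, with this or any other profile, for the full three-dimensional problem \eqref{P1}, \eqref{P2}.

The proof rests on two observations. First, the flow near the neck is to leading order the plane radial flow that closes a circular hole at speed $1/2$. The error in the radial velocity is $O(\sqrt r)$, uniformly in $m$ (Sections \ref{linear} and \ref{velocity}). Second, this error loses one derivative, with a constant of order one. For analytic curves it therefore uses up the width of the strip of analyticity at a bounded speed. The neck admits a strip of width about $\sqrt m$ and closes in a time of order $m$, so there is width to spare (Section \ref{closing}). No spectral information on the linearised problem is needed.

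Several tools are borrowed. We use the abstract Cauchy--Kovalevskaya theorem of Nirenberg and Nishida \cite{Nir,Nis}. Obtaining analyticity from a translation parameter is a device of Angenent \cite{Ang}, applied to \eqref{P1}, \eqref{P2} in \cite{EP}. Lemma \ref{decay} is a standard type of decay estimate; a scalar analogue is \cite[Proposition 2.4]{FJ}. Uniform Korn inequalities outside thin tubes are also used in slender body theory \cite{MOS}.\\

{\bf Notation and assumptions:}
Let $\T=\R/L\mathbb Z$, and let $|\xi|$ be the distance of $\xi\in\T$ from $0$. The curve $\Gamma$ is parametrised by $X_*=(R_*,Z_*):\T\to\R^2$, subject to the following conditions.
\begin{enumerate}
\item[(G1)] $X_*$ is real analytic and injective, and $|X_*'|=1$.
\item[(G2)] $X_*(0)=0$, $Z_*'(0)=1$, $R_*''(0)>0$, and $R_*(\xi)>0$ for $\xi\ne0$.
\end{enumerate}
Thus there is $c_*>0$ with $R_*(\xi)\ge c_*|\xi|^2$ and $|X_*(\xi)-X_*(\xi')|\ge c_*|\xi-\xi'|$. All constants below depend only on $L$, on $c_*$, on the width of a complex strip in which $X_*$ is holomorphic, and on a bound for $X_*$ in that strip. In particular, they never depend on $m$. We write $\lesssim$ and $\approx$ for estimates with such constants. We always assume that $0<m\le\bar m$ with a small constant $\bar m$.

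A field is called \emph{axisymmetric} if it is invariant under rotations about the axis and under reflections in planes containing the axis. An axisymmetric vector field has the form $v_re_r+v_ze_z$, and we identify it with $(v_r,v_z)$.

The natural length at a point of $\Omega_m$ is its distance $r$ from the axis. Fix $\alpha=1/2$. For $\gamma\in\R$, the space $\cC_\gamma$ consists of the complex-valued fields on $\Omega_m$ with finite norm
\[
\|f\|_{\cC_\gamma}=\sup_{x\in\Omega_m} r^{-\gamma}\big(|f(x)|+r^\alpha[f]_{C^\alpha(\Omega_m\cap B(x,r/4))}\big).
\]
On the boundary this length is
\[
\rho(\xi)=\rho_m(\xi)=m+R_*(\xi)\approx m+|\xi|^2 .
\]
With $I(\xi)=\,]\xi-\rho/4,\xi+\rho/4[$ we define, for functions on $\T$,
\[
|f|_{0,\gamma}=\sup_{\xi}\rho^{-\gamma}\big(|f(\xi)|+\rho^\alpha[f]_{C^\alpha(I(\xi))}\big),\qquad
|f|_{1,\gamma}=|f|_{0,\gamma}+|f'|_{0,\gamma-1}.
\]
Under multiplication the indices $\gamma$ add. Velocities $W=(W_r,W_z)$ and displacements $Y=(Y_r,Y_z)$ of the curve are measured in the norms
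\[
\|W\|_{\cV_m}=|W_r|_{1,1/2}+|W_z|_{1,0},\qquad
\|Y\|_{\cY_m}=\frac{|Y_r(0)|}{m}+|Y_z(0)|+\|Y'\|_{\cV_m}.
\]
Integration of $Y'$ gives
\begin{equation}\label{Ysize}
|Y_r|\lesssim\|Y\|_{\cY_m}\,\rho,\qquad |Y_z|\lesssim\|Y\|_{\cY_m}.
\end{equation}

{\bf Statement of the main result:}
By an \emph{analytic axisymmetric solution} on $[0,T[$ we mean the following. The surfaces $S(t)$ are generated by embedded analytic curves $\Gamma(t)=X(\T,t)\subset\{r>0\}$. The map $X$ belongs to $C^1([0,T[;C^j(\T))$ for all $j$. Finally $\partial_tX=u\circ X$, where $(u,p)$ is an axisymmetric solution of \eqref{P1} and of the stress condition in \eqref{P2}.

\begin{theo}\label{main}
Let $\Gamma$ satisfy (G1), (G2). There are $\eps_0,C>0$ such that for $0<\eps\le\eps_0$ the problem \eqref{P1}, \eqref{P2} with $\Omega(0)=\Omega_\eps$ has an analytic axisymmetric solution on an interval $[0,T[$, with $|T-2\eps|\le C\eps^{3/2}$ and with the following properties.
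\begin{enumerate}[(a)]
\item The distance $m(t)$ of $S(t)$ from the axis satisfies
\[
\Big|m(t)-\frac{T-t}{2}\Big|\le C\,(T-t)^{3/2}.
\]
\item Parametrised proportionally to arc length, the curves $\Gamma(t)$ stay within $C\eps^{1/4}$ of $\Gamma$ in $C^2$. As $t\to T$, they converge in $C^2$ to an embedded curve $\Gamma(T)$ that touches the axis at exactly one point $(0,z_T)$.
\item $|u|\le C$. For $1\le\beta\le\infty$, the norm $\|\nabla u(t)\|_{L^\beta(\Omega(t))}$ stays bounded as $t\to T$ if and only if $\beta<5/2$.
\end{enumerate}
\end{theo}

The meridian curve remains regular, so the singularity lies entirely in the azimuthal curvature. It has precisely the form assumed in \cite{BDH}.

\begin{coro}\label{cusp}
In Theorem \ref{main}, $(T-t)\max_{S(t)}|H|\to2$ as $t\to T$. Near the point $z_Te_z$, the limit surface $S(T)$ is the union of two cusps $z-z_T=\pm\sigma_\pm(r)$. There is $a=R_*''(0)+O(\eps^{1/4})$ such that
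\[
\frac{\sigma_\pm(r)}{\sqrt r}\to\sqrt{\frac2a},\qquad \sigma_\pm'(r)\to+\infty,\qquad
\frac{r\,\sigma_\pm''(r)}{\sigma_\pm'(r)}\to-\frac12\qquad\text{as } r\to0 .
\]
In particular, near $r=0$ both functions satisfy the conditions (A1)--(A3) of \cite{BDH} for every opening parameter $\theta<1/2$.
\end{coro}

\begin{rem}
Consider a curve that is close to $\Gamma+\eps e_r$ in the supremum norm on a complex strip. After a vertical translation and a change of parameter it is again of the form $\widetilde\Gamma+\tilde\eps e_r$, and $\widetilde\Gamma$ satisfies (G1), (G2) with comparable constants. Hence, for small $\eps$, the singularity persists under small axisymmetric analytic perturbations. No reflection symmetry in $z$ is required. Since $a$ is close to $R_*''(0)$, the final profile is not universal.
\end{rem}

\begin{rem}
We do not treat non-axisymmetric perturbations, inertia or a viscous gas. For a viscous gas the parabolic regime is expected to end shortly before pinch-off \cite{Dos}. The toroidal geometry is used because its meridian curve stays off the axis. A closed bubble has two poles, and it is not covered by the theorem.
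\end{rem}

\section{Estimates near a thin neck}\label{linear}

In this section we estimate the linear Stokes system in $\Omega_m$, uniformly in $m$.

Near the origin, $\Gamma$ is a graph $r=h_*(z)\approx z^2$. We fix $r_1>0$ so small that, within $\{r<2r_1,\ |z|<2r_1\}$,
\[
\Omega_m=\{r>h_m(z)\},\qquad h_m=m+h_*,\qquad |h_*'|\le\tfrac12 .
\]
For $|z_0|\le r_1$ and $\ell\le r_1$ let $Q_\ell=Q_\ell(z_0)=\{r<\ell,\ |z-z_0|<\ell\}$. We call $Q_\ell$ \emph{$\delta$-thin} if $h_m\le\delta\ell$ on $[z_0-\ell,z_0+\ell]$. We may assume that $Q_{r_1}(0)$ is $\frac12$-thin.

If a point near the neck moves radially outwards, its distance from $S_m$ grows linearly. Away from the neck, $S_m$ is uniformly smooth. Therefore $\Omega_m$, and $\Omega_m\cap Q_\ell$ for $\frac12$-thin $Q_\ell$, are John domains with a uniform constant. The inequalities of Korn and Sobolev--Poincar\'e (Appendix, (I)) thus hold in these domains with uniform constants.

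Let $F$, $g$ and $G$ be axisymmetric fields with $\int_{S_m}G\cdot e_z=0$. We look for an axisymmetric pair $(v,q)\in H^1\times L^2$ such that $\divv v=g$ and
\begin{equation}\label{lin}
\int_{\Omega_m}\Pi(v,q):\nabla\varphi=\Lambda(\varphi):=\int_{\Omega_m}F:\nabla\varphi+\int_{S_m}G\cdot\varphi
\qquad\text{for all }\varphi\in H^1(\Omega_m).
\end{equation}
By averaging over the symmetry group, it is enough to require \eqref{lin} for axisymmetric $\varphi$. Regarding $G$ as a function of $\xi$, we set
\[
M=\|F\|_{\cC_{-1/2}}+\|g\|_{\cC_{-1/2}}+|G|_{0,-1/2}.
\]
By linearity we may assume in the proofs that the data are real.

\begin{lemma}\label{energy}
Let $M<\infty$.
\begin{enumerate}[(a)]
\item If $Q_\ell$ is $\frac12$-thin and $\varphi$ vanishes outside $Q_\ell$, then $|\Lambda(\varphi)|\lesssim M\ell\,\|\nabla\varphi\|_{L^2}$. Moreover, $\|g\|_{L^2(\Omega_m\cap Q_\ell)}\lesssim M\ell$.
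\item Problem \eqref{lin} has a solution, unique up to adding a multiple of $e_z$ to $v$, and $\|\nabla v\|_{L^2}+\|q\|_{L^2}\lesssim M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We integrate $\partial_r\varphi$ along radial lines and use $h_m\le r$. This gives
\[
\int_{S_m}|G||\varphi|\lesssim M\iiint h_m(z)^{1/2}\,|\partial_r\varphi|\,dr\,d\vartheta\,dz\le M\int_{\Omega_m}r^{-1/2}|\nabla\varphi|\,dx .
\]
The term with $F$ obeys the same bound, and $|g|\le Mr^{-1/2}$. Since $\int_{Q_\ell}r^{-1}dx\lesssim\ell^2$, both claims follow.

(b) We work with axisymmetric fields modulo $e_z$. The mean of such a field is a multiple of $e_z$. The mean of the skew part of its gradient is an invariant skew matrix, hence zero. Korn's inequality therefore gives $\|\nabla\varphi\|_{L^2}\lesssim\|D\varphi\|_{L^2}$.

We have $\Lambda(e_z)=0$. Using a cut-off function, part (a) near the origin, the trace inequality elsewhere and Poincar\'e's inequality, we obtain $|\Lambda(\varphi)|\lesssim M\|\nabla\varphi\|_{L^2}$.

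For axisymmetric $q\in L^2(\Omega_m)$, the field $\varphi=\nabla\Delta^{-1}(q1_{\Omega_m})$, computed in $\R^3$, is axisymmetric. It satisfies $\divv\varphi=q$ in $\Omega_m$ and $\|\nabla\varphi\|_{L^2}\le\|q\|_{L^2}$. It is admissible because \eqref{lin} imposes no boundary condition on test functions. So coercivity and the inf-sup condition hold uniformly, and the standard theory of saddle point problems applies.
\end{proof}

The next lemma says that a thin neck is invisible at scales larger than its radius. Let
\[
\Theta(\ell)=\ell^{-2}\int_{\Omega_m\cap Q_\ell}\big(|\nabla v|^2+|q|^2\big).
\]

\begin{lemma}\label{decay}
There are $\tau,\delta\in\,]0,\frac12[$ and $C$ such that, whenever $Q_\ell$ is $\delta$-thin,
\[
\Theta(\tau\ell)\le\tfrac12\,\Theta(\ell)+CM^2 .
\]
\end{lemma}

\begin{proof}
Put $Q=Q_1(0)$. By interior regularity there is $C_0\ge1$ such that every solution of the homogeneous Stokes system in $Q$ satisfies
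\begin{equation}\label{interior}
\int_{Q_\tau}\big(|\nabla v|^2+|q|^2\big)\le C_0\tau^3\int_Q\big(|\nabla v|^2+|q|^2\big)\qquad\text{for }\tau\le\tfrac12 .
\end{equation}
Let $\tau=1/(4C_0)$, and suppose that the claim fails with $\delta=1/n$ and $C=n$ for all large $n$. In the $n$-th counterexample $\Theta(\ell)\ge\tau^2\Theta(\tau\ell)>\tau^2nM^2$.

We rescale $Q_\ell$ to $Q$ and normalise. This yields uniformly John domains $U_n$ with $Q\cap\{r>1/n\}\subset U_n\subset Q$, and pairs $(v_n,q_n)$ with $\int_{U_n}v_n=0$ and
\begin{equation}\label{contra}
\int_{U_n}\big(|\nabla v_n|^2+|q_n|^2\big)=1,\qquad \int_{U_n\cap Q_\tau}\big(|\nabla v_n|^2+|q_n|^2\big)>\frac{\tau^2}2 .
\end{equation}
By Lemma \ref{energy}(a), $\divv v_n\to0$ in $L^2$. Moreover, uniformly for $\varphi\in H^1(U_n)$ vanishing near $\partial Q$,
\begin{equation}\label{almost}
\Big|\int_{U_n}\Pi(v_n,q_n):\nabla\varphi\Big|\le o(1)\,\|\nabla\varphi\|_{L^2(U_n)} .
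\end{equation}

We extend $v_n$, $\nabla v_n$ and $q_n$ by zero to $Q$. The $v_n$ are bounded in $L^6$, and they are precompact in $L^2$ away from the axis. So along a subsequence $v_n\to v$ strongly in $L^2(Q)$, while $\nabla v_n\rightharpoonup\nabla v$ and $q_n\rightharpoonup q$. Here $v\in H^1(Q)$, because a line is removable for $H^1$ in $\R^3$. By \eqref{almost}, $(v,q)$ solves the homogeneous Stokes system in all of $Q$.

It remains to show that the convergence is locally strong. Let $\tilde v_n=v_n-v$ and $\tilde q_n=q_n-q$ on $U_n$. Suppose that $\varphi_n\in H^1(U_n)$ are supported in a fixed compact subset of $Q$ and that $1_{U_n}\nabla\varphi_n\rightharpoonup0$ in $L^2$. Then \eqref{almost} gives
\[
\int_{U_n}\Pi(\tilde v_n,\tilde q_n):\nabla\varphi_n\to0 .
\]
Let $\chi\in C_c^\infty(Q)$. The choice $\varphi_n=\chi^2\tilde v_n$ gives $\int_{U_n}\chi^2|D\tilde v_n|^2\to0$, since $\tilde v_n\to0$ and $\divv\tilde v_n\to0$ in $L^2(U_n)$. Korn's inequality for $\chi\tilde v_n$ then gives $\int_{U_n}\chi^2|\nabla\tilde v_n|^2\to0$, and this holds for every such $\chi$.

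Next let $\psi_n=\nabla\Delta^{-1}(\chi\tilde q_n1_{U_n})$. This sequence tends to zero weakly in $H^1(Q)$ and strongly in $L^2(Q)$. The choice $\varphi_n=\chi\psi_n$ now gives $\int_{U_n}\chi^2\tilde q_n^2\to0$.

Consequently the second integral in \eqref{contra} converges to the left-hand side of \eqref{interior}. The latter is at most $C_0\tau^3=\tau^2/4$, which is a contradiction.
\end{proof}

From now on we normalise $v$ by $\int_\T v_z(X_*(\xi)+me_r)\,d\xi=0$.

\begin{prop}\label{uniform}
The solution of \eqref{lin} satisfies
\[
\|\nabla v\|_{\cC_{-1/2}}+\|q\|_{\cC_{-1/2}}+\sup_{\Omega_m}|v|+\|v\circ(X_*+me_r)\|_{\cV_m}\lesssim M .
\]
\end{prop}

\begin{proof}
We first claim that for every $x=(r,\vartheta,z)\in\Omega_m$,
\begin{equation}\label{morrey}
\int_{\Omega_m\cap B(x,r/2)}\big(|\nabla v|^2+|q|^2\big)\lesssim M^2r^2 .
\end{equation}
By Lemma \ref{energy}(b) we may assume that $r$ is small. Then $x$ is near the origin and $m+z^2\lesssim r$. On $[z-\ell,z+\ell]$ we thus have $h_m\lesssim r+\ell^2$. Hence there are constants $K\ge2$ and $\ell_0>0$ such that $Q_\ell(z)$ is $\delta$-thin for $Kr\le\ell\le\ell_0$. Since $\Theta(\ell_0)\lesssim M^2$, iteration of Lemma \ref{decay} gives $\Theta(Kr)\lesssim M^2$. This proves \eqref{morrey}.

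After a dilation by $1/r$, the boundary of $\Omega_m$ in $B(x,r/2)$ is uniformly smooth. The local Schauder estimate (Appendix, (II)) and \eqref{morrey} now bound $\nabla v$ and $q$ in $\cC_{-1/2}$.

By axisymmetry $v_r/r=e_\vartheta\cdot(\nabla v)e_\vartheta$, so that $\|v_r\|_{\cC_{1/2}}\lesssim M$. Any two points of $\Omega_m$ are joined by a path on which the integral of $r^{-1/2}$ is bounded. Together with the normalisation, this gives $|v_z|\lesssim M$. The bound for the trace follows from these two estimates and the bound for $\nabla v$.
\end{proof}

\section{The velocity of the interface}\label{velocity}

Let $X=(R,Z):\T\to\{r>0\}$ be an embedded $C^{2,\alpha}$ curve, oriented like $\Gamma$. In the solid of revolution bounded by it, let $(u,p)$ be the axisymmetric solution of \eqref{P1} and $\Pi(u,p)\nu=-H\nu$, normalised by $\int_\T u_z\circ X\,d\xi=0$. We define
\[
\cN(X)=u\circ X+\tfrac12e_r .
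\]
Then \eqref{P1}, \eqref{P2} is solved by any solution of
\begin{equation}\label{evol}
\partial_tX=-\tfrac12e_r+\cN(X).
\end{equation}
A real shift of the parameter does not change the solid or the normalisation. Hence
\begin{equation}\label{shift}
\cN(X(\cdot+\zeta))=\cN(X)(\cdot+\zeta)\qquad\text{for }\zeta\in\R .
\end{equation}
We now show that the radial part of $\cN$ is small at the neck, and that this remains true for complex curves.

\begin{prop}\label{holo}
There is $\eta\in\,]0,1[$ such that for every $m\le\bar m$ there exists a holomorphic map $N_m$ from the complex ball $\{\|Y\|_{\cY_m}<\eta\}$ to $\cV_m$ with
\[
\|N_m(Y)\|_{\cV_m}\lesssim1
\]
and with the following property. If $Y$ is real, then $X=X_*+me_r+Y$ is an embedded curve with $\rho/2\le R\le2\rho$, and $N_m(Y)=\cN(X)$.
\end{prop}

\begin{proof}
\emph{Step 1: change of variables.} Near the boundary of the meridian section of $\Omega_m$ we use the coordinates
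\[
(s,\xi)\mapsto X_*(\xi)+me_r+s\,\big(Z_*'(\xi),-R_*'(\xi)\big),\qquad 0\le s\le s_0 .
\]
For small $s_0$ they are uniformly smooth, and $r\approx\rho(\xi)+s$. We extend a function $f$ from $\T$ to $\Omega_m$ by
\begin{equation}\label{ext}
\widehat f(s,\xi)=\chi(s)\int f(\xi+sy)\,\omega(y)\,dy ,
\end{equation}
and by zero outside this collar. Here $\omega$ is a smooth probability density supported in $[-\frac14,\frac14]$, and $\chi\in C_c^\infty([0,s_0[)$ equals one on $[0,s_0/2]$. Let
\[
\Phi(x)=x+\widehat{Y_r}\,e_r+\widehat{Y_z}\,e_z,\qquad b=\widehat R .
\]
By \eqref{Ysize} and Lemma \ref{extension},
\begin{equation}\label{Phi}
\|\nabla\Phi-I\|_{\cC_0}+\|\widehat{Y_r}\|_{\cC_1}\lesssim\|Y\|_{\cY_m},\qquad
\|\nabla b\|_{\cC_{1/2}}\lesssim1,\qquad |b|\lesssim\rho+s^2 .
\end{equation}
Note that the azimuthal entry of $\nabla\Phi-I$ is $\widehat{Y_r}/r$.

Let $Y$ be real and $\eta$ small. On the meridian section, which is a translate of a fixed smooth domain, $\Phi$ is a $C^1$-small perturbation of the identity. It changes $r$ by a factor between $1/2$ and $2$. So $X$ is embedded, and $\Phi$ maps $\Omega_m$ diffeomorphically onto the solid $\Omega$ bounded by the surface $S$ generated by $X$.

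\emph{Step 2: the leading flow.} Let $Y$ still be real. In this step $r$ and $\nabla$ refer to $\Omega$, and $b$ is transported to $\Omega$ by $\Phi$. Thus $b=r$ on $S$. We put
\[
u_0=-\frac{b}{2r}\,e_r ,
\]
so that $u_0=-\frac12e_r$ on $S$. A direct computation gives
\[
\divv u_0=-\frac{\partial_rb}{2r},\qquad 2Du_0=\Pi_0-\frac1r\sym(e_r\otimes\nabla b),\qquad
\Pi_0=\frac b{r^2}\,(e_r\otimes e_r-e_\vartheta\otimes e_\vartheta).
\]
Moreover $\divv\Pi_0=r^{-2}\partial_rb\;e_r$ in $\Omega$, and $\Pi_0\nu=(\nu_r/r)e_r$ on $S$. We integrate $\Pi_0:\nabla\varphi$ by parts and use that $\varphi_r/r=(e_\vartheta\otimes e_\vartheta):\nabla\varphi$ for axisymmetric $\varphi$. It follows that $u=u_0+u_1$ solves the Stokes problem with $\Pi(u,p)\nu=-H\nu$ if and only if
\begin{equation}\label{corr}
\int_\Omega\Pi(u_1,p):\nabla\varphi=\int_\Omega F:\nabla\varphi+\int_SG\cdot\varphi,\qquad\divv u_1=g,
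\end{equation}
where
\[
F=\frac1r\sym(e_r\otimes\nabla b)+\frac{\partial_rb}{r}\,e_\vartheta\otimes e_\vartheta,\qquad
g=\frac{\partial_rb}{2r},\qquad G=-H\nu-\frac{\nu_r}r\,e_r .
\]
Put $\omega_X=(R'^2+Z'^2)^{1/2}$. In terms of $X$ we have
\[
\nu=\frac{(-Z',R')}{\omega_X},\qquad \kappa=\frac{R''Z'-R'Z''}{\omega_X^3},\qquad H=\kappa+\frac{\nu_r}R ,
\]
and therefore
\begin{equation}\label{G}
G=-\kappa\,\nu-\frac{\nu_r}{R}\,(\nu+e_r).
\end{equation}
The large azimuthal curvature $1/R$ is now multiplied by $\nu+e_r$, which is small at the neck.

\emph{Step 3: the problem in $\Omega_m$.} Let $A=(\nabla\Phi)^{-1}$, $J=\det\nabla\Phi$, $v=u_1\circ\Phi$ and $q=p\circ\Phi$. Then \eqref{corr} becomes the problem \eqref{lin} with the data
\begin{equation}\label{data}
\begin{gathered}
J(F\circ\Phi)A^{\sf T}+\Big\{\Pi(v,q)-J\big(2\sym(\nabla v\,A)-qI\big)A^{\sf T}\Big\},\\
g\circ\Phi+\Big\{\tr\big(\nabla v\,(I-A)\big)\Big\},\qquad\qquad \frac{R\,\omega_X}{\rho}\,G .
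\end{gathered}
\end{equation}
In $F\circ\Phi$ and $g\circ\Phi$, the radius is $r+\widehat{Y_r}$ and the gradient of $b$ is $A^{\sf T}\nabla b$. All these expressions make sense for complex $Y$ in the ball. They are built from bounded affine functions of $Y$ by products, inverses and a square root near $1$, so they depend holomorphically on $Y$.

We estimate them for complex $Y$. By \eqref{Phi}, $1/(r+\widehat{Y_r})$ is bounded in $\cC_{-1}$ and $A^{\sf T}\nabla b$ is bounded in $\cC_{1/2}$. Hence $J(F\circ\Phi)A^{\sf T}$ and $g\circ\Phi$ are bounded in $\cC_{-1/2}$.

Next, $|R'|_{1,1/2}+|Z'|_{1,0}+|1/R|_{0,-1}\lesssim1$, which gives $|\kappa|_{0,-1/2}\lesssim1$. In a fixed neighbourhood of $\xi=0$ the function $Z'$ is close to $1$, and
\[
\nu+e_r=\frac1{\omega_X}\Big(\frac{R'^2}{\omega_X+Z'},\,R'\Big).
\]
Outside this neighbourhood $\rho\approx1$. Thus $|\nu+e_r|_{0,1/2}\lesssim1$, and \eqref{G} gives $|G|_{0,-1/2}\lesssim1$. The compatibility condition for \eqref{lin} holds, because $R\,\omega_XG_z=(RZ'/\omega_X)'$.

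The two terms in braces in \eqref{data} are linear in $(\nabla v,q)$. By \eqref{Phi} their norm on $\cC_{-1/2}$ is at most $C\eta$. For small $\eta$, Proposition \ref{uniform} and a Neumann series therefore give a solution $(v,q)$. It depends holomorphically on $Y$, and
\begin{equation}\label{vbound}
\|\nabla v\|_{\cC_{-1/2}}+\sup_{\Omega_m}|v|+\|v\circ(X_*+me_r)\|_{\cV_m}\lesssim1 .
\end{equation}
We set $N_m(Y)=v\circ(X_*+me_r)$. For real $Y$, Step 2 shows that $u=u_0+v\circ\Phi^{-1}$ is the normalised Stokes solution, whence $N_m(Y)=\cN(X)$.
\end{proof}

We now pass to analytic curves. Consider real functions on $\T$ that extend holomorphically to the strip $\{|\mathrm{Im}\,\xi|<w\}$, and put
\[
|W|_{m,w}=\sup_{|\zeta|<w}\|W(\cdot+\zeta)\|_{\cV_m},\qquad
\|Y\|_{m,w}=\sup_{|\zeta|<w}\|Y(\cdot+\zeta)\|_{\cY_m},
\]
where $\zeta$ is complex. Let $0<w'<w\le\sqrt m$. Cauchy's estimate in $\zeta$ gives the first of the inequalities
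\begin{equation}\label{cauchy}
|W'|_{m,w'}\le\frac{|W|_{m,w}}{w-w'},\qquad \|W\|_{m,w'}\lesssim\frac{|W|_{m,w}}{w-w'} .
\end{equation}
The second follows from the first, since $|W_r(\zeta)|/m\le|W|_{m,w}/\sqrt m$.

Because $R_*(0)=R_*'(0)=0$ and $\rho\ge m$, we have $\|X_*(\cdot+\zeta)-X_*\|_{\cY_m}\lesssim|\zeta|/\sqrt m$ for $|\zeta|\le\sqrt m$. We can thus fix $c_0\in\,]0,1[$ such that
\begin{equation}\label{wm}
\|X_*(\cdot+\zeta)-X_*\|_{\cY_m}\le\eta/8\qquad\text{for }|\zeta|\le w(m):=c_0\sqrt m .
\end{equation}

\begin{coro}\label{analytic}
Let $w\le w(m)$, and let $X_i=X_*+me_r+Y_i$ with $\|Y_i\|_{m,w}\le3\eta/8$ for $i=1,2$. Then
\[
|\cN(X_i)|_{m,w}\lesssim1,\qquad|\cN(X_1)-\cN(X_2)|_{m,w}\lesssim\|Y_1-Y_2\|_{m,w}.
\]
\end{coro}

\begin{proof}
Put $Y_i^\zeta=X_i(\cdot+\zeta)-X_*-me_r$. By \eqref{wm}, $\zeta\mapsto Y_i^\zeta$ is a holomorphic map of the disc $|\zeta|<w$ into the closed ball of radius $\eta/2$ in $\cY_m$. For real $\zeta$, Proposition \ref{holo} and \eqref{shift} give
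\[
N_m(Y_i^\zeta)=\cN(X_i)(\cdot+\zeta).
\]
The left-hand side is holomorphic in $\zeta$. So $\cN(X_i)$ extends holomorphically to the strip of width $w$, and the identity holds on the whole disc. The first estimate follows. The second follows because a bounded holomorphic map on the ball of radius $\eta$ is Lipschitz on the ball of radius $\eta/2$.
\end{proof}

\section{Closing the neck}\label{closing}

We solve \eqref{evol} in steps. In each step the radius of the neck decreases by a fixed small fraction, and so does the width of the strip. Put
\[
\lambda=\eta/8,\qquad w^-(m)=(1-\lambda/8)\,w(m).
\]

\begin{lemma}\label{step}
Let $m$ be small, and let $X^0=X_*+me_r+Y$ with $\|Y\|_{m,w(m)}\le\eta/8$. Then \eqref{evol} has a solution
\[
X(t)=X^0-\tfrac t2\,e_r+E(t),\qquad0\le t\le2\lambda m,
\]
with $E(0)=0$ and $\|X(t)-X_*-me_r\|_{\cY_m}<\eta$. It satisfies
\begin{equation}\label{Ebound}
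|\partial_\xi^jE(t)|_{m,w^-(m)}\lesssim m^{1-j/2}\qquad\text{for }j=0,1,2,3 .
\end{equation}
\end{lemma}

\begin{proof}
We solve $\partial_tE=\mathcal F(t,E)$, where
\[
\mathcal F(t,E)=\cN\big(X^0-\tfrac12\min\{t,2\lambda m\}\,e_r+E\big),
\]
in the scale of norms $\|\cdot\|_{m,w}$, $0<w<w(m)$. The translation in this formula has norm at most $\lambda=\eta/8$. So Corollary \ref{analytic} applies as long as $\|E\|_{m,w}<\eta/8$.

Together with \eqref{cauchy}, the corollary gives the hypotheses of the Cauchy--Kovalevskaya theorem (Appendix, (III)), with constants independent of $m$. Hence there is $a_0>0$, independent of $m$, such that a solution with $\|E(t)\|_{m,w}<\eta/8$ exists for $t<a_0(w(m)-w)$.

We take $w=(1-\lambda/16)w(m)$. The time of existence is then $a_0c_0\lambda\sqrt m/16$, which exceeds $2\lambda m$ for small $m$. Corollary \ref{analytic} gives $|\partial_tE|_{m,w}\lesssim1$, and so $|E(t)|_{m,w}\lesssim m$. Since $w-w^-(m)\approx\sqrt m$, the estimate \eqref{Ebound} follows from \eqref{cauchy}.
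\end{proof}

The norm $\|\cdot\|_{\cY_m}$ becomes stronger as $m$ decreases. We must therefore check that the increments from early steps remain small at all later scales. This is true provided that the parameter is centred at the neck after each step.

\begin{prop}\label{induction}
Let $\eps$ be small. Then there are sequences $t_k$, $m_k$, $\xi_k$ with $t_0=\xi_0=0$, $m_0=\eps$ and
\begin{equation}\label{seq}
t_{k+1}=t_k+2\lambda m_k,\qquad|m_{k+1}-(1-\lambda)m_k|\lesssim m_k^{3/2},\qquad|\xi_{k+1}-\xi_k|\lesssim m_k,
\end{equation}
and a solution $X$ of \eqref{evol} on $[0,\sup t_k[$ with $X(\cdot,0)=X_*+\eps e_r$, such that the functions
\[
Y_k=X(\xi_k+\cdot\,,t_k)-X_*-m_ke_r
\]
satisfy
\begin{equation}\label{Hk}
Y_{k,r}(0)=Y_{k,r}'(0)=0,\qquad\|Y_k\|_{m_k,w(m_k)}\le\eps^{1/4}.
\end{equation}
On $[t_k,t_{k+1}]$ the solution is the one given by Lemma \ref{step} for $X^0=X(\xi_k+\cdot\,,t_k)$.
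\end{prop}

\begin{proof}
We have $Y_0=0$. Suppose that the construction has been carried out up to $t_n$. Lemma \ref{step} continues the solution to $t_{n+1}$. For $k\le n$ and $t\in[t_k,t_{k+1}]$ we write
\begin{equation}\label{Ek}
X(\xi_k+\cdot\,,t)=X(\xi_k+\cdot\,,t_k)-\tfrac12(t-t_k)\,e_r+E_k(\cdot\,,t),
\end{equation}
where $E_k$ obeys \eqref{Ebound} with $m=m_k$.

\emph{Step 1: the new neck.} Let $\xi$ be real with $|\xi|\le w(m_n)/2$, and let $t\in[t_n,t_{n+1}]$. By \eqref{Hk} we have $|Y_{n,r}'|\le\eps^{1/4}\sqrt{m_n}$ on the disc of radius $w(m_n)$. Cauchy's estimate gives $|Y_{n,r}''(\xi)|\lesssim\eps^{1/4}$. By \eqref{Ebound},
\[
|E_{n,r}(\xi,t)|\lesssim m_n^{3/2},\qquad|E_{n,r}'(\xi,t)|\lesssim m_n,\qquad|E_{n,r}''(\xi,t)|\lesssim m_n^{1/2}.
\]
Hence $R''(\xi_n+\xi,t)=R_*''(0)+O(\eps^{1/4})$ and $R'(\xi_n,t)=O(m_n)$. It follows that $R(\cdot,t)$ has a local minimum at a point $\xi(t)$ with
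\begin{equation}\label{neck}
|\xi(t)-\xi_n|\lesssim m_n,\qquad R(\xi(t),t)=m_n-\tfrac12(t-t_n)+O(m_n^{3/2}).
\end{equation}
We set $\xi_{n+1}=\xi(t_{n+1})$ and $m_{n+1}=R(\xi_{n+1},t_{n+1})$. This gives \eqref{seq} and the two equalities in \eqref{Hk} for the new index. For small $\eps$ we have $m_{k+1}\le(1-\lambda/2)m_k$ for all $k\le n$.

\emph{Step 2: decomposition of $Y_{n+1}$.} We abbreviate $Y=Y_{n+1}$, $m=m_{n+1}$, $w=w(m)$ and $E_k=E_k(\cdot,t_{k+1})$. Put $\delta_k=\xi_{n+1}-\xi_k$. Summing a geometric series, we get $|\delta_k|\lesssim m_k$. Also $w\le(1-\lambda/4)w(m_k)$. For small $\eps$ we therefore have
\[
w+|\delta_k|\le w^-(m_k)\qquad\text{for }0\le k\le n .
\]
So \eqref{Ebound} applies to $E_k(\cdot+\delta_k+\zeta)$ whenever $|\zeta|<w$. By \eqref{Ek}, up to a constant multiple of $e_r$,
\begin{equation}\label{sum}
Y=X_*(\cdot+\delta_0)-X_*+\sum_{k=0}^nE_k(\cdot+\delta_k).
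\end{equation}

\emph{Step 3: the axial component.} The norm $|\cdot|_{1,0}$ can only decrease when $m$ decreases. Hence \eqref{Ebound} gives, for $|\zeta|<w$,
\[
|Y_z(\zeta)|+|Y_z'(\cdot+\zeta)|_{1,0}\lesssim\eps+\sum_k\sqrt{m_k}\lesssim\sqrt\eps .
\]

\emph{Step 4: the radial component.} Since $Y_r'(0)=0$, we may subtract from each term in the derivative of \eqref{sum} its value at $0$. Thus $Y_r'=f_*+\sum_kf_k$, where
\[
f_*=R_*'(\cdot+\delta_0)-R_*'-R_*'(\delta_0),\qquad f_k=E_{k,r}'(\cdot+\delta_k)-E_{k,r}'(\delta_k).
\]
We use the weight $\rho=\rho_m$, and we let $|\zeta|<w$. Note that $|\xi|+|\zeta|\lesssim\sqrt{\rho(\xi)}$. The function $f_*$ vanishes at $0$, and its first two derivatives are $O(\eps)$ in a fixed strip. Hence $|f_*(\cdot+\zeta)|_{1,1/2}\lesssim\eps$. We claim that
\begin{equation}\label{old}
|f_k(\cdot+\zeta)|_{1,1/2}\lesssim\sqrt{m_k}.
\end{equation}

At points with $|\xi|\ge\sqrt{m_k}$ we have $\rho\le\rho_{m_k}\lesssim\rho$. There the required bound is \eqref{Ebound} with $j=1$, together with $|E_{k,r}'(\delta_k)|\lesssim m_k\lesssim\sqrt{m_k}\sqrt\rho$.

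For $|\xi|\le2\sqrt{m_k}$ we have $\rho_{m_k}\approx m_k$. So \eqref{Ebound} with $j=2,3$ gives
\[
|f_k'(\xi+\zeta)|\lesssim\sqrt{m_k},\qquad|f_k''(\xi+\zeta)|\lesssim1 .
\]
Since $f_k(0)=0$, it follows that $|f_k(\xi+\zeta)|\lesssim\sqrt{m_k}\,(|\xi|+|\zeta|)\lesssim\sqrt{m_k}\sqrt\rho$. At points with $|\xi|\le\sqrt{m_k}$, the remaining terms of the norm are bounded by
\[
\rho^{1/2}\sup_{I(\xi)}|f_k'(\cdot+\zeta)|+\rho^{3/2}\sup_{I(\xi)}|f_k''(\cdot+\zeta)|\lesssim m_k .
\]
This proves \eqref{old}.

Summation gives $|Y_r'(\cdot+\zeta)|_{1,1/2}\lesssim\sqrt\eps$. In particular $|Y_r'|\lesssim\sqrt\eps\sqrt m$ on the disc of radius $w$. As $Y_r(0)=0$, we get $|Y_r(\zeta)|\lesssim\sqrt\eps\,m$ on that disc.

Altogether $\|Y\|_{m,w}\le C\sqrt\eps$, with $C$ independent of $n$. For small $\eps$ this is at most $\eps^{1/4}$, which closes the induction.
\end{proof}

{\bf Proof of Theorem \ref{main}.}
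Let $T=\lim t_k$. By \eqref{seq},
\[
T-t_n=\sum_{k\ge n}2\lambda m_k=\sum_{k\ge n}\big(2(m_k-m_{k+1})+O(m_k^{3/2})\big)=2m_n+O(m_n^{3/2}).
\]
In particular $T=2\eps+O(\eps^{3/2})$. The curves of Proposition \ref{induction} are analytic, and they are embedded by Proposition \ref{holo}. On each interval $[t_k,t_{k+1}]$ the solution is continuously differentiable in $t$ with values in a space of analytic functions. By \eqref{evol}, the one-sided time derivatives at $t_k$ agree. So we have an analytic axisymmetric solution on $[0,T[$.

We first prove (b). For $t\in[t_n,t_{n+1}]$,
\[
X(\xi,t)=X_*(\xi)+\Big(\eps-\frac t2\Big)e_r+\sum_{k=0}^nE_k\big(\xi-\xi_k,\min\{t,t_{k+1}\}\big).
\]
Put $\rho_k=\rho_{m_k}(\xi-\xi_k)$. By \eqref{Ebound}, $|E_k|+|E_k'|\lesssim\sqrt{m_k}$. Using \eqref{Ebound} once with $j=2$ and once with $j=1$, we also get
\begin{equation}\label{second}
|E_{k,r}''|+\sqrt{\rho_k}\,|E_{k,z}''|\lesssim\min\Big\{\sqrt{\rho_k},\,\sqrt{\frac{m_k}{\rho_k}}\Big\}\le m_k^{1/4}.
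\end{equation}
For $k\le n$ we have $|R'(\xi,t)|\lesssim\sqrt{\rho_n}\lesssim\sqrt{\rho_k}$, since $|\xi_n-\xi_k|\lesssim m_k$. So \eqref{second} also bounds $R'E_{k,z}''$.

The series $\sum m_k^{1/4}$ converges, and its sum is $O(\eps^{1/4})$. Therefore $X$, $X'$, $R''$ and $R'Z''$ converge uniformly as $t\to T$, and they stay within $C\eps^{1/4}$ of the corresponding quantities for $X_*$. The same is then true of the unit tangent and of the curvature $\kappa$. This gives the $C^2$ bound and the $C^2$ convergence in (b). The limit curve is embedded, because it is $C^1$-close to $\Gamma$. Finally, $\rho_n/2\le R\le2\rho_n$ implies $R(\xi,T)\approx|\xi-\xi_\infty|^2$, where $\xi_\infty=\lim\xi_n$. So $\Gamma(T)$ touches the axis exactly once.

We turn to (a). By what was just shown, $R(\cdot,t)$ is strictly convex on a fixed neighbourhood of $0$, and it is bounded below by a positive constant outside. Hence the point $\xi(t)$ in \eqref{neck} is its global minimum point. For $t\in[t_n,t_{n+1}]$ we obtain
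\[
m(t)=m_n-\tfrac12(t-t_n)+O(m_n^{3/2})=\tfrac12(T-t)+O(m_n^{3/2}).
\]
Since $m_n\approx T-t$, this proves (a).

For (c), let $t\in[t_n,t_{n+1}]$, and use the representation $u=u_0+v\circ\Phi^{-1}$ from Proposition \ref{holo} with $m=m_n$. By \eqref{Phi} and \eqref{vbound}, $u$ is bounded. Moreover, in the collar,
\[
|\nabla u|\circ\Phi\lesssim\frac{\rho}{(\rho+s)^2}+r^{-1/2},
\]
and outside the collar $\nabla u$ is bounded. The volume element in the collar is comparable to $(\rho+s)\,ds\,d\xi\,d\vartheta$. Hence, for $1<\beta<4$,
\[
\int_{\Omega(t)}|\nabla u|^\beta\lesssim_\beta1+\int_\T\rho^{2-\beta}\,d\xi .
\]
Conversely, let $\rho(\xi)$ be smaller than a suitable constant and let $s\le\rho(\xi)$. Then $b\approx r\approx\rho$, so that $|\nabla u|\ge|u_r|/r\gtrsim1/\rho$. Thus, for a constant $c>0$ and all finite $\beta$,
\[
\int_{\Omega(t)}|\nabla u|^\beta\gtrsim_\beta\int_{|\xi|<c}\rho^{2-\beta}\,d\xi .
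\]
Since $\rho\approx m_n+|\xi|^2$, these integrals stay bounded as $n\to\infty$ exactly when $\beta<5/2$. The cases $\beta=1$ and $\beta=\infty$ follow from H\"older's inequality. \qed\\

{\bf Proof of Corollary \ref{cusp}.}
We have $H=\kappa+\nu_r/R$ with bounded $\kappa$, and $\nu_r=-1$ at the minimum of $R$. Hence $\max|H|=1/m(t)+O(1)$, and the first claim follows from (a).

By (b), near $(0,z_T)$ the curve $\Gamma(T)$ is a graph $r=h(z)$ of class $C^2$. It satisfies $h(z_T)=h'(z_T)=0$ and $h''(z_T)=a=R_*''(0)+O(\eps^{1/4})>0$. The functions $\sigma_\pm$ are given by the two branches of the inverse of $h$. So $\sigma_\pm'=1/|h'|$ and $r\sigma_\pm''/\sigma_\pm'=-hh''/h'^2$, and Taylor's formula gives the three limits. The conditions (A1)--(A3) of \cite{BDH} ask that $\sigma$ be continuous with $\sigma(0)=0$, of class $C^2$ with $\sigma'>0$ for $r>0$, that $\sigma'(0+)=+\infty$, and that $r\sigma''/\sigma'\ge\theta-1$. They follow. \qed

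\appendix
\section{Auxiliary results}

We use three results from the literature.

\smallskip
(I) \emph{Korn and Sobolev--Poincar\'e inequalities} \cite{ADM,Boj}. Let $U\subset\R^3$ be a bounded John domain and $v\in H^1(U;\R^3)$. Let $\bar v$ be the mean of $v$, and let $K_v$ be the mean of the skew part of $\nabla v$. Then
\[
\|\nabla v-K_v\|_{L^2}\le C\|Dv\|_{L^2},\qquad\|v-\bar v\|_{L^6}\le C\|\nabla v\|_{L^2},
\]
where $C$ depends only on the John constant. If $\operatorname{diam}U\approx1$, then estimating $K_v$ on an interior ball also gives $\|\nabla v\|_{L^2}\le C(\|Dv\|_{L^2}+\|v\|_{L^2})$.

\smallskip
(II) \emph{Local Schauder estimate} \cite{ADN,GM}. Let $\partial U\cap B_2$ be smooth or empty. Let $(v,q)$ satisfy $\divv v=g$ in $U\cap B_2$, and the identity \eqref{lin} on $U$ for test functions supported in $B_2$. Then
\[
\|(\nabla v,q)\|_{C^\alpha(U\cap B_1)}\le C\big(\|(\nabla v,q)\|_{L^2(U\cap B_2)}+\|(F,g)\|_{C^\alpha(U\cap B_2)}+\|G\|_{C^\alpha(\partial U\cap B_2)}\big),
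\]
where $C$ depends only on the smoothness bounds of $\partial U\cap B_2$.

\smallskip
(III) \emph{Abstract Cauchy--Kovalevskaya theorem} \cite{Nir,Nis}. Let $\mathcal A_w$, $0<w<w_0$, be Banach spaces with $\mathcal A_w\subset\mathcal A_{w'}$ and $\|\cdot\|_{w'}\le\|\cdot\|_w$ for $w'<w$. Suppose that for all $w'<w$ the map $\mathcal F$ is continuous from $[0,\infty[\,\times\{\|E\|_w<b_0\}$ to $\mathcal A_{w'}$, and that
\[
\|\mathcal F(t,E_1)-\mathcal F(t,E_2)\|_{w'}\le\frac{K\,\|E_1-E_2\|_w}{w-w'},\qquad\|\mathcal F(t,0)\|_w\le\frac K{w_0-w}.
\]
Then there are $a_0>0$ and a solution of $\partial_tE=\mathcal F(t,E)$, $E(0)=0$, which for every $w$ belongs to $C^1([0,a_0(w_0-w)[\,;\mathcal A_w)$ and satisfies $\|E(t)\|_w<b_0$. The number $a_0$ depends only on $K$ and $b_0$, since dividing $t$ and $w$ by $w_0$ reduces the statement to $w_0=1$.

\smallskip
It remains to estimate the extension \eqref{ext}.

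\begin{lemma}\label{extension}
Let $\gamma\in\{0,\frac12\}$, and let $\sup|f|+|f'|_{0,\gamma}\le1$. Then $\widehat f=f$ on $S_m$, and $\|\nabla\widehat f\|_{\cC_\gamma}\lesssim1$. If in addition $|f|\lesssim\rho$, then $|\widehat f|\lesssim\rho+s^2$ in the collar, and $\|\widehat f\|_{\cC_1}\lesssim1$.
\end{lemma}

\begin{proof}
The derivatives of $\widehat f$ with respect to $\xi$ and $s$ consist of terms of two kinds. The term containing $\chi'$ is uniformly Lipschitz and is supported where $r\approx1$. The other terms are $\chi(s)$ times
\[
P(s,\xi)=\int f'(\xi+sy)\,\tilde\omega(y)\,dy,\qquad\tilde\omega(y)\in\{\omega(y),\,y\,\omega(y)\}.
\]
Since $\rho(\xi+sy)\le\rho(\xi)+s\approx r$, we have $|P|\lesssim r^\gamma$. In view of this bound, it suffices to estimate the H\"older quotient for pairs of points at distance at most $cr$, with a small constant $c$.

If $s\le\rho(\xi)/8$, then $r\approx\rho(\xi)$, and all arguments of $f'$ that occur lie in $I(\xi)$. The H\"older quotient of $P$ is then $O(r^{\gamma-\alpha})$. If $s\ge\rho(\xi)/8$, then $s\approx r$. We write
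\[
P=\frac1s\int f'(\xi')\,\tilde\omega\Big(\frac{\xi'-\xi}{s}\Big)\,d\xi'
\]
and differentiate the kernel, which gives $|\nabla P|\lesssim r^{\gamma-1}$. This proves the bound for $\nabla\widehat f$.

Finally, $\rho(\xi+sy)\lesssim\rho(\xi)+s^2$, because $\rho\approx m+|\xi|^2$. So $|f|\lesssim\rho$ implies $|\widehat f|\lesssim\rho+s^2\lesssim r$. Since $\nabla\widehat f$ is bounded, $\widehat f$ is bounded in $\cC_1$.
\end{proof}

\end{document}
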